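\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\VH}{\mathsf{V}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\PH}{\mathsf{P}}
\newcommand{\AH}{\mathsf{A}}
\newcommand{\UH}{\mathsf{U}}
\newcommand{\tSigma}{\tilde{\Sigma}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
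\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}
\title[Non-compact Calabi--Yau integrable systems]{Existence and classification of non-compact Calabi--Yau integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hitchin systems are known to arise as intermediate Jacobian fibrations of non-compact Calabi--Yau threefolds. We prove a converse. First we show that a Calabi--Yau threefold gives rise to an algebraic integrable system whenever its volume form has poles but no zeros on a projective orbifold compactification. The polar divisor may have arbitrary singularities and multiplicities. We then classify these systems near a general point and up to isogeny. Apart from a flat factor and a factor of universally bounded rank, each of them is a product of systems of Jacobians or Prym varieties of curves on Poisson surfaces and of additive, multiplicative or elliptic Hitchin systems. As an application, the Seiberg--Witten geometry of every isolated quasi-homogeneous canonical hypersurface singularity of large rank is governed by a Seiberg--Witten curve. The proof follows the abstract Seiberg--Witten differential through the minimal model program.
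\end{abstract}

\maketitle

\section{Introduction}
An \emph{algebraic integrable system} is a proper map from a holomorphic symplectic manifold whose general fibers are polarized Lagrangian tori. The dimension of its base is called its \emph{rank}. Two constructions of such systems have been especially influential.

The first starts from curves. The Jacobians of curves moving in a Poisson surface form an integrable system (\cite{Bea2}, \cite{DM2}, \cite{Hur}), and so do their Prym varieties if the surface has a suitable involution. Hitchin systems \cite{Hit} for the classical groups are of this kind. For general groups one uses cameral curves, which also have multiplicative and elliptic versions (\cite{HM}, \cite{DG}). We call all of these \emph{spectral systems}.

The second starts from Calabi--Yau threefolds. Donagi and Markman \cite{DM1} showed that the intermediate Jacobians of a complete family of compact Calabi--Yau threefolds form an integrable system, whose fibers are in general not abelian varieties. For non-compact threefolds they can be abelian varieties, and here the two constructions meet. Diaconescu, Donagi and Pantev \cite{DDP}, following \cite{DDD}, realized the adjoint Hitchin systems of type $\mathrm{ADE}$ by non-compact Calabi--Yau threefolds. Beck \cite{Beck} did so for all simple adjoint groups, and Lee and Lee \cite{LL} treated meromorphic Hitchin systems.

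These works leave two basic questions. Which non-compact Calabi--Yau threefolds give integrable systems? And is their relation to Hitchin systems a feature of specially constructed examples, or is it the rule? The lack of a general answer to the first question is pointed out in \cite[Section 5.2]{DDD} and in the introduction of \cite{Beck}. Iliev and Manivel \cite{IM} raise it for log Calabi--Yau threefolds. The goal of this article is to answer both questions for the following class.

A \emph{compactified Calabi--Yau threefold} $(Y,\Omega)$ is a projective threefold $Y$ with quotient singularities and a rational $3$-form $\Omega$ without zeros, whose polar divisor $D$ is non-zero and contains $\mathrm{Sing}(Y)$. Then $X=Y-D$ is a smooth quasi-projective Calabi--Yau threefold. The divisor $D$ may be reducible, non-reduced and arbitrarily singular.

\begin{introthm}[= Theorem \ref{thm:existence}]\label{Thm1}
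Every compactified Calabi--Yau threefold $(Y,\Omega)$ lies in a complete family $\Y\to B$ of deformations that fix the scheme $D$ and the residue of $\Omega$. The base is smooth of dimension $h^{2,1}(Y)$, and the intermediate Jacobian fibration $J^2(\Y)\to B$ is an algebraic integrable system.
\end{introthm}

For a smooth Fano threefold with a smooth K3 surface $D$, this is due to Markushevich \cite{Mar} and Iliev--Manivel \cite{IM}. Kontsevich and Soibelman \cite[Section 7]{KS} obtain integrable systems, under further assumptions, when $Y$ is smooth and $D$ has normal crossing support. Our proof adapts the argument of Tian and Todorov; see \cite{KKP} for related results with fixed boundary.

The main result is the classification. An integrable system is called \emph{flat} if its fibers are isomorphic to each other.

\begin{introthm}[= Theorem \ref{thm:main}]\label{Thm2}
There is an absolute constant $N$ with the following property. Locally over a dense open subset of $B$, the system $J^2(\Y)\to B$ is isogenous to the product of a flat system, finitely many systems of Jacobians of curves on Poisson surfaces, and at most one further factor. This factor is
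\begin{enumerate}[label=\alph*)]
\item a system of Prym varieties of curves on a Poisson surface with an anti-Poisson involution, or
\item an additive, multiplicative or elliptic Hitchin system for a simply-laced root system of rank at most $8$, or
\item of rank at most $N$.
\end{enumerate}
\end{introthm}

Thus \emph{every irreducible, non-flat Calabi--Yau integrable system of rank greater than $N$ is spectral}. The isogeny identifies the symplectic structures. The spectral systems that occur are complete: their fibers are entire Jacobians or Prym varieties, up to the fixed part coming from the ambient surface. As a consequence, the superconformal field theories that Shapere--Vafa \cite{SV} and Xie--Yau \cite{XY} attach to threefold singularities have a Seiberg--Witten curve as soon as their rank exceeds $N$ (Corollary \ref{cor:sing}).

The constant $N$ comes from the boundedness of terminal Fano threefolds and is not explicit. We do not decide which factors in c) are spectral, and we do not treat the invariants under a finite group that are used for folding in \cite{Beck}.

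For a single threefold, the intermediate Jacobians of blow-ups, conic bundles and del Pezzo fibrations are classical (\cite{CG}, \cite{Bea1}, \cite{Kan}). So is the passage from a del Pezzo surface with an anticanonical curve to cameral data (\cite{Loo}, \cite{FMW}). What has to be shown is that the resulting curves move in \emph{fixed} surfaces, that their motion computes the symplectic form, and that singular birational models contribute nothing else. We use the Hodge-theoretic language of \cite{Beck} and proceed as follows.
\begin{enumerate}[label=\roman*)]
\item A decomposition of the variation of Hodge structures (VHS) decomposes the integrable system (Section \ref{s:systems}).
\item The polar divisors of $\Omega$ do not vary, and the simple ones are Poisson surfaces (Section \ref{s:cy}).
\item The minimal model program decomposes $H^3(Y)$. A residue computation identifies the symplectic structure on each summand with the motion of a curve in the boundary (Section \ref{s:main}).
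\end{enumerate}
Section \ref{s:spectral} defines the spectral systems, and Section \ref{s:sing} contains the application to singularities.

\section{Seiberg--Witten differentials and products}\label{s:systems}
All VHS are rational and polarizable, and cohomology has rational coefficients unless stated otherwise. Tate twists are suppressed.

\begin{dfn}
A \emph{system} $(B,\VH,\phi)$ consists of a VHS $\VH$ of weight $1$ on a complex manifold $B$ and an isomorphism $\phi:TB\to F^1\VH_\Oo$ which is $\nabla$-closed as a $\VH_\Oo$-valued $1$-form. An \emph{isogeny} is an isomorphism of such triples. The system is \emph{flat} if $\VH$ is locally constant as a VHS.
\end{dfn}

Locally $\phi=\nabla\lambda$, and $\lambda$ is an abstract Seiberg--Witten differential in the sense of \cite[Section 2]{Beck}. For a lattice $\VH_\Z\subset\VH$, the $1$-forms $\langle\gamma,\phi\rangle$ with $\gamma\in\VH_\Z^\vee$ are closed. Hence the canonical symplectic form descends to the family of abelian varieties $T^*B/\VH_\Z^\vee$. This makes every family in its isogeny class an algebraic integrable system.

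\begin{lem}\label{lem:product}
If $\VH=\bigoplus_i\VH_i$, then $(B,\VH,\phi)$ is locally the product of the systems $(B_i,\VH_i,\phi)$, where $B_i$ is a leaf of the distribution $\phi^{-1}(F^1\VH_i)$.
\end{lem}
\begin{proof}
Trivialize the local systems and write $\lambda=(\lambda_i):B\to\bigoplus_i\VH_{i,\C}$. The image of $d\lambda_i$ is $F^1\VH_i$, so $\lambda_i$ is locally a submersion onto a submanifold $L_i$ with tangent spaces $F^1\VH_i$. Thus $\VH_i$ and $\lambda_i$ are pulled back from $L_i$, and $B\to\prod_iL_i$ is a local isomorphism.
\end{proof}

Over a polydisc every VHS is a direct sum of irreducible ones. We call it \emph{variable} if none of these is constant. There are no non-zero morphisms from a variable VHS to a constant one.

\section{VHS of spectral systems}\label{s:spectral}
We describe three kinds of \emph{spectral data} over a polydisc $B$. Each determines a VHS $\PH$, a constant sub-VHS $\AH\subset\PH$ and a meromorphic differential $\psi(v)$ for every $v\in TB$.

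\subsection{Curves on Poisson surfaces}
A \emph{Poisson surface} $(S,\sigma)$ is a smooth projective surface with a rational $2$-form without zeros. Data of \emph{Jacobian type} consist of $(S,\sigma)$, a family $\mathcal{C}\to B$ of smooth projective curves and a map $s:\mathcal{C}\to S$. We require that $s$ maps each $C_b$ birationally onto a curve with no component in the polar locus. Put
\[
\PH_b=H^1(C_b),\qquad \AH_b=s^*H^1(S),\qquad \psi(v)=(\iota_ws^*\sigma)_{|C_b},
\]
where $w$ is any local lift of $v$ to $\mathcal{C}$.

Data of \emph{Prym type} have in addition an involution $\tau$ of $S$ with $\tau^*\sigma=-\sigma$ which preserves the curves $s(C_b)$. Then $\PH$ and $\AH$ are replaced by their anti-invariant parts.

\subsection{Cameral curves}
Fix a compact Riemann surface $\Sigma$ and a connected one-dimensional algebraic group $\G$ over $\C(\Sigma)$, with an isomorphism $\mathrm{Lie}(\G)\cong K_\Sigma$ over $\C(\Sigma)$. So $\G$ is additive, a torus or an elliptic curve. Let $R$ be a simply-laced root system with root lattice $\Lambda$ and Weyl group $W$. Data of \emph{Hitchin type} consist of
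\begin{enumerate}[label=\roman*)]
\item a smooth family of Galois covers $\tSigma_b\to\Sigma$, whose group $\Gamma$ acts on $R$, such that the induced $\Aut(R)/W$-cover does not depend on $b$;
\item a family of $\Gamma$-equivariant homomorphisms $\chi_b:\Lambda\to\G(\C(\tSigma_b))$ that kill no root.
\end{enumerate}
Put
\[
\PH_b=\Hom_\Gamma(\Lambda,H^1(\tSigma_b)),\qquad \psi(v)=\partial_v\chi .
\]
The derivative is taken at a fixed point of $\Sigma$ and has values in $\mathrm{Lie}(\G)=K_\Sigma$. If $\G$ is a constant elliptic curve, $\AH$ consists of the maps $\nu\mapsto\chi(\nu)^*\eta$ with $\eta\in H^1(\G)$. Otherwise $\AH=0$.

\begin{dfn}\label{dfn:spectral}
A system $(B,\VH,\phi)$ is of Jacobian, Prym or Hitchin type if there are data of that type, with $\psi(v)$ holomorphic and in $F^1\PH$ for all $v$, and an isomorphism $\VH\cong\PH/\AH$ carrying $\phi$ to $\psi$. In each case the system is called \emph{spectral}.
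\end{dfn}

\begin{rem}
For smooth curves in $S$, the form $\psi(v)$ is holomorphic exactly when their intersection with the polar divisor is fixed to first order. For additive $\G$, the datum $\chi_b$ is a point of a meromorphic Hitchin base, and $\psi$ is the derivative of the Seiberg--Witten differential of \cite[Section 3.6]{Beck}. Dividing by $\AH$ generalizes the passage from $GL(n)$ to $SL(n)$. Singular spectral curves have to be allowed, since they already occur for $SO(2n)$ \cite{Hit}.
\end{rem}

\section{Non-compact Calabi--Yau integrable systems}\label{s:cy}
We regard $Y$ as an orbifold, so that forms, vector fields and divisors are taken in local charts. Hodge theory and the $\partial\bar\partial$-lemma hold in this setting, and holomorphic forms remain holomorphic on a resolution (\cite{Bai}, \cite[Section 1]{St1}). Since $K_Y=-D$, we have $H^0(K_Y)=0$. Hence $H^3(Y)$ is a Tate twist of a Hodge structure of weight $1$, with $F^2H^3(Y)=H^1(\Omega^2_Y)$. Contraction with $\Omega$ gives
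\begin{equation}\label{eq:contraction}
T_Y(-D)\cong\Omega^2_Y.
\end{equation}

\subsection{Families with fixed boundary}
\begin{dfn}
A \emph{family with fixed boundary} consists of
\begin{enumerate}[label=\roman*)]
\item a submersion of orbifolds $\Y\to B$, projective locally over $B$, with a relative divisor $\D$ and a generator $\Omega$ of $K_{\Y/B}(\D)$, whose fibers are compactified Calabi--Yau threefolds;
\item an isomorphism $\D\cong D\times B$ of possibly non-reduced spaces over $B$, under which $\Res\Omega\in H^0(\omega_{\D/B})$ does not depend on $b$.
\end{enumerate}
\end{dfn}

Let $v$ be a vector field on $B$. A local holomorphic lift $\tilde v$ to $\Y$ is \emph{good} if it preserves the ideal of $\D$ and induces the horizontal lift on $D\times B$. Good lifts exist locally, their brackets are good, and two good lifts of $v$ differ by a section of $T_{\Y/B}(-\D)$. The condition on the residue says that the relative form $L_{\tilde v}\Omega$ is holomorphic. Good lifts $\tilde v_i$ on an open cover define the Kodaira--Spencer class
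\begin{equation}\label{eq:phi}
\phi(v)=[\iota_{\tilde v_k-\tilde v_i}\Omega]\in H^1(Y_b,\Omega^2_{Y_b}).
\end{equation}
The family is \emph{complete} if $\phi$ is an isomorphism.

\begin{thm}\label{thm:existence}
Every compactified Calabi--Yau threefold is a fiber of a complete family with fixed boundary. For every such family, $(B,H^3(Y_b),\phi)$ is a system. In particular, $J^2(\Y)\to B$ is an algebraic integrable system.
\end{thm}

This follows from Propositions \ref{p:closed} and \ref{p:complete}. We first note that the boundary remains fixed on birational models. Let $\tilde\Y\to\Y$ be the functorial log resolution of $(\Y,\D)$. It is smooth over $B$, because the pair is locally a product. A prime divisor on any model is called \emph{polar} if $\Omega$ has a pole along it.

\begin{lem}\label{lem:polar}
Let $B$ be a polydisc.
\begin{enumerate}[label=\alph*)]
\item Let $\Y'\to\Y$ be a proper normal model such that $\tilde\Y\dashrightarrow\Y'$ is a birational contraction. Then good lifts are regular on $\Y'$. Each polar divisor of $\Y'$ is a product $S\times B$ on which they are horizontal. If the pole is simple, the residue $\sigma$ of $\Omega$ on $S$ does not depend on $b$.
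\item For $p=1,2$, a holomorphic $p$-form on $\tilde Y$ that restricts to zero on all polar divisors is zero. In particular, $H^1(\tilde Y_b)$ is constant.
\end{enumerate}
\end{lem}
\begin{proof}
a) By functoriality, good lifts are regular on $\tilde\Y$ and tangent to the components of the preimage of $\D$. So they are regular in codimension one on $\Y'$, and therefore everywhere. If $u$ is a difference of good lifts, then $\iota_u\Omega$ is holomorphic on $\tilde\Y$, so $u$ vanishes along every polar divisor. Good lifts thus define a connection on that divisor. It is flat because brackets of good lifts are good, and it integrates by properness. Finally $L_{\tilde v}\sigma=\Res L_{\tilde v}\Omega=0$.

b) Since $K_Y=-D$, the threefold $\tilde Y$ is uniruled \cite{MM}. Its holomorphic forms are pulled back from the base of its maximal rationally connected fibration. A free rational curve in a general fiber has negative canonical degree, so it meets a polar divisor. Hence some polar divisor dominates the base.
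\end{proof}

\subsection{The Seiberg--Witten differential}
\begin{prop}\label{p:closed}
For a family with fixed boundary, $\phi$ is $\nabla$-closed. With a suitable sign convention in \eqref{eq:phi}, the restriction of $\phi(v)$ to $X_b$ is $\nabla_v[\Omega]$.
\end{prop}
\begin{proof}
Work near a fiber $Y_0$. Locally the projection $\D\to D$ extends to retractions $p_i$ of $\Y$ onto $Y_0$. The forms $\Omega_i=p_i^*\Omega_0$ are closed meromorphic $3$-forms on the total space. Along the fibers $\Omega_i-\Omega$ is holomorphic, since the residues agree.

The differences $\Omega_k-\Omega_i$ are holomorphic on the total space. Indeed, put $p_t=(1-t)p_i+tp_k$ in a chart, and let $h$ be an equation of $D$. Then $p_t^*h$ is an equation of $\D$, and it divides $\partial_tp_t$. So $\iota_{\partial_t}p^*\Omega_0$ is holomorphic, and the homotopy formula gives the claim.

A partition of unity now yields a $(3,0)$-form $\hat\Omega$ on $\Y-\D$ which equals $\Omega$ along the fibers and for which all $\hat\Omega-\Omega_i$ extend smoothly. Then $\Theta=d\hat\Omega$ is a smooth closed $4$-form on $\Y$ that vanishes on the fibers. Integrating it over flat families of $3$-cycles shows that $v\mapsto[\iota_v\Theta]\in H^3(Y_b,\C)$ is $\nabla$-closed. This $1$-form has type $(1,0)$ because $H^0(K_{Y_b})=0$. By Cartan's formula it restricts to $\nabla[\Omega]$ on $X_b$.

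Let $\tilde v_i$ be the good lift in $\ker dp_i$. The relative form $\gamma_i=\iota_{\tilde v_i}\hat\Omega$ is smooth, and $\gamma_k-\gamma_i=\iota_{\tilde v_k-\tilde v_i}\Omega$. The $(2,1)$-part of $\iota_v\Theta$ is $-\bar\partial\gamma_i$, so it is a Dolbeault representative of $\phi(v)$.
\end{proof}

\subsection{Construction of complete families}
\begin{prop}\label{p:complete}
Every compactified Calabi--Yau threefold $(Y,\Omega)$ is the central fiber of a complete family with fixed boundary.
\end{prop}
\begin{proof}
Let $\theta:\Omega^2_Y\to T_Y(-D)\subset T_Y$ be the inverse of \eqref{eq:contraction}. For smooth $\partial$-closed $(2,1)$-forms $\beta,\beta'$, the Tian--Todorov identity (\cite{Tian}, \cite{Tod}) reads
\[
[\theta\beta,\theta\beta']=\pm\,\theta\,\partial(\iota_{\theta\beta}\beta').
\]
It holds on $X$, and hence on $Y$ because $\iota_{\theta\beta}\beta'$ is smooth on $Y$. The usual recursion needs only this identity, the $\partial\bar\partial$-lemma and Kuranishi's estimates, so it applies without change. For a harmonic basis $\beta_i$ of $H^{2,1}(Y)$, it gives a convergent series $\beta(b)=\sum_i b_i\beta_i+\cdots$ of $\partial$-closed forms such that $\mu(b)=\theta\beta(b)$ is an integrable Beltrami differential. We obtain a complex structure $\Y$ on $Y\times B$ for a small polydisc $B$. As in loc.\ cit., $\Omega_b=e^{\iota_{\mu(b)}}\Omega$ is a holomorphic volume form on $X_b$. Note that $\Omega_b-\Omega$ is smooth on all of $Y$.

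Let $h$ be a local equation of $D$. Since $h$ divides $\mu$, the $(0,1)$-form $\bar\partial_\Y h/h$ is smooth and $\bar\partial$-closed, say equal to $\bar\partial g$. The holomorphic functions $he^{-g}$ define a relative divisor $\D$. The form $h\Omega_b$ is smooth and nowhere zero, so $\Omega_b$ generates $K_{\Y/B}(\D)$.

Let $\partial_v$ be the lift of $v$ given by the smooth product structure. Then $\bar\partial(\partial_v)$ is the $(1,0)$-part of $\pm\partial_v\mu$, which is vertical and divisible by $h$. By the Dolbeault lemma for $T_{\Y/B}(-\D)$, there are local holomorphic lifts $\tilde v=\partial_v+hu$ with $u$ smooth and vertical. Such lifts preserve the ideal of $\D$, are unique modulo $T_{\Y/B}(-\D)$ and are closed under brackets. They define a flat connection on $\D$, and so an isomorphism $\D\cong D\times B$. The form
\[
L_{\tilde v}\Omega_b=\partial_v\Omega_b+d\,\iota_{hu}\Omega_b
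\]
is smooth, hence holomorphic, so the residue is constant. At $b=0$ we have $\phi(\partial_{b_i})=\pm[\beta_i]$, so $\phi$ is an isomorphism near $0$.

It remains to prove projectivity, which was not used in Lemma \ref{lem:polar} a). The injectivity in Lemma \ref{lem:polar} b) holds for $b=0$, and thus for the nearby K\"ahler fibers. The flat continuation of an ample class of $Y$ has type $(1,1)$ on the fixed polar divisors of $\tilde Y_b$. So its $(2,0)$-part vanishes. A multiple of it is therefore the class of a line bundle on $\Y$, which is relatively ample near $0$.
\end{proof}

\begin{rem}
The map $H^3(Y_b)\to W_3H^3(X_b)$ is surjective, and its kernel is constant by Lemma \ref{lem:polar}. So $J^2(\Y)$ differs by a flat factor from the fibration defined by the pure part of $H^3(X_b)$. The $\mathrm{ADE}$ families of \cite{DDP} have fixed boundary once their surface fibers are closed up in weighted projective space. Indeed, $\Omega$ then has a double pole along the hyperplane $x_0=0$ at infinity, and the Hitchin invariants enter the equation with a factor $x_0^2$.
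\end{rem}

\section{Isogeny with spectral systems}\label{s:main}
By Kawamata \cite{Kaw}, $\Q$-factorial terminal Fano threefolds of Picard number one form a bounded family. Choose $N$ such that each of them has a resolution with $b_3\leq 2N$.

\begin{thm}\label{thm:main}
Let $\Y\to B$ be a complete family with fixed boundary. Locally over a dense open subset of $B$, the system $(B,H^3(Y_b),\phi)$ is isogenous to the product of a flat system, finitely many systems of Jacobian type and at most one further system. The latter is of Prym type, or of Hitchin type with $\mathrm{rk}\,R\leq 8$, or of rank at most $N$.
\end{thm}

By Lemma \ref{lem:product} it suffices to decompose the VHS. We say that a summand of $H^3(Y_b)$ has a given type if the system on its leaf does. The proof has two steps:
\begin{enumerate}[label=\Roman*)]
\item each step of the minimal model program splits off at most a summand of Jacobian type and a constant one;
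\item the final Mori fiber space accounts for the rest.
\end{enumerate}
Signs and powers of $2\pi i$ are suppressed. They can be absorbed in $\sigma$ or in the isomorphism $\mathrm{Lie}(\G)\cong K_\Sigma$.

\subsection{The minimal model program}\label{ss:mmp}
Locally the family is induced from a Hilbert scheme. We carry out all algebraic constructions on the geometric generic fiber over the Zariski closure of the image of $B$, and then spread them out. After removing a proper analytic subset and shrinking $B$ to a polydisc, all varieties and maps below come in flat, topologically trivial families. We shrink in this way without further notice and mostly omit $b$.

We refer to \cite{KM} for the minimal model program. Run it on $\tilde Y$, first over $Y$ and then absolutely. Since $Y$ is uniruled, we obtain
\[
Y\longleftarrow Y^0\dashrightarrow Y^1\dashrightarrow\cdots\dashrightarrow Y^m\overset{\pi}{\longrightarrow}Z .
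\]
Each $Y^j$ is $\Q$-factorial and terminal, so its singularities are isolated. The divisor $K_{Y^0}$ is nef over $Y$, and $\pi$ is a Mori fiber space. Let $U^j\subset Y^j$ be the open set over which all preceding steps from $Y^0$ are isomorphisms. Its complement has codimension at least two.

\begin{lem}\label{lem:models}
\begin{enumerate}[label=\alph*)]
\item The exceptional divisors of $Y^0\to Y$ are polar, and $\Omega$ has no zeros on any $Y^j$. We denote its polar divisor by $D^j$.
\item A curve $\ell\subset Y^j$ that meets $U^j$ satisfies $D^0\cdot\ell\leq D^j\cdot\ell$. Equality holds only if $\ell\subset U^j$.
\item If $S$ is a component of $D^j$ of multiplicity one, then $\sigma=\Res_S\Omega$ makes the minimal resolution of its normalization a Poisson surface.
\end{enumerate}
\end{lem}
\begin{proof}
a) By the negativity lemma, the exceptional divisors have discrepancy $\leq0$. So they lie over $\mathrm{Sing}(Y)\subset D$ and are polar. The later steps extract no divisors.

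b) On a suitable common resolution, $K_{Y^0}-K_{Y^j}$ is effective and its support is the preimage of $Y^j-U^j$ \cite[Lemma 3.38]{KM}.

c) By adjunction, $\sigma$ has no zeros in codimension one on the normalization. On the minimal resolution its divisor is relatively nef with non-positive push-forward. So it is non-positive by the negativity lemma.
\end{proof}

Choose resolutions $\tilde Y^j\to Y^j$ that are isomorphisms over the smooth locus, and a smooth model $\hat Y$ dominating all of them and $\tilde Y$. For a prime divisor $E$ with resolution $\tilde E$, the restriction $H^3(\hat Y)\to H^3(\tilde E)$ is adjoint to the Gysin map $H^1(\tilde E)\to H^3(\hat Y)$. A class in its kernel is said to \emph{vanish on $E$}. We use two standard facts.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} A class in $H^3$ of a smooth projective threefold that is zero on a Zariski-open set is a sum of Gysin classes from the divisors in the complement \cite[8.2.8]{Del1}.
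\item\label{H2} Let $q:\hat Y\to Y'$ be a birational morphism, with $Y'$ smooth or $Y'=Y$. Then $q^*H^3(Y')$ consists of the classes that vanish on all $q$-exceptional divisors.
\end{enumerate}
The second follows from the first, because $q^*H^3(Y')=(\ker q_*)^\perp$.

Let $\HH_j\subset H^3(\hat Y)$ consist of the classes that vanish on every divisor which is exceptional over $Y^j$ or polar on $Y^j$. By \ref{H2} and Lemma \ref{lem:models} a), we have $\HH_j\subset H^3(\tilde Y^j)$ and
\begin{equation}\label{eq:filtration}
H^3(Y)\supset\HH_0\supset\HH_1\supset\dots\supset\HH_m .
\end{equation}
The quotient $H^3(Y)/\HH_0$ embeds in the cohomology of the resolved polar divisors of $Y^0$. So it is constant by Lemma \ref{lem:polar}.

\begin{lem}\label{lem:isotropic}
Let $\UH\subset\HH_m$ be a variable sub-VHS that is zero on a Zariski-open subset $O$ of the smooth locus of $Y^m$. Then $\UH$ embeds in $\bigoplus_EH^3(\tilde E)$, where $E$ runs through the prime divisors of $Y^m$ outside $O$.
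\end{lem}
\begin{proof}
The kernel vanishes on all divisors of $\tilde Y^m$ outside $O$, so it is isotropic by \ref{H1}. It is primitive, because it is variable while $H^5(\tilde Y^m)$ is constant by Lemma \ref{lem:polar} b). By the Hodge--Riemann relations it is zero.
\end{proof}

\subsection{Rational curves and the boundary}
Integration over the members of a family of rational curves with parameter space $T_b$ defines a map $a:H^1(\hat Y,\Omega^2)\to H^0(T_b,\Omega^1)$. If the curves are the rulings of a divisor $E$, birationally ruled over a smooth projective curve $C$, then $a$ is induced by
\[
a_E:H^3(\hat Y)\to H^3(\tilde E)\cong H^1(C).
\]
The next proposition connects $\phi$ with the Poisson structure of the boundary.

\begin{prop}\label{p:residue}
\begin{enumerate}[label=\alph*)]
\item Let $T\to B$ be a submersion parametrizing rational curves in the fibers $Y^0_b$. Assume that they meet $D^0$ in at most two points, transversally and where $Y^0$ and $D^0$ are smooth. Let $s_k$ be the maps from $T$ to the fixed polar divisors given by these points. Then, for any lift $w$ of $v$ to $T$,
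\[
a(\phi(v))=\sum_k(\iota_ws_k^*\sigma)_{|T_b}.
\]
\item Let $E\subset Y^j$ be a non-polar, birationally ruled prime divisor whose general ruling $\ell$ satisfies $D^j\cdot\ell\leq1$. Assume that $H^3(Y)$ does not vanish on $E$. Then $D^j\cdot\ell=1$ and $\ell\subset U^j$. Moreover, $\ell$ meets $D^0$ in a single point as in a), so that $a_E(\phi(v))=(\iota_ws^*\sigma)_{|C}$.
\end{enumerate}
\end{prop}

The proof is postponed to Section \ref{ss:proofresidue}. For a smooth Fano threefold with smooth $D$, part a) is \cite[Theorem A]{AGG}.

\subsection{Divisorial contractions}
\begin{prop}\label{p:step}
For $j<m$ we have $\HH_j=\HH_{j+1}\oplus\VH\oplus(\text{constant})$, where $\VH$ is zero or of Jacobian type.
\end{prop}
\begin{proof}
We may assume that the step contracts a non-polar divisor $E$ on which $H^3(Y)$ does not vanish. Otherwise $\HH_j=\HH_{j+1}$. In particular $H^1(\tilde E)\neq0$. If $E$ were contracted to a point, then $-K_{Y^j}$ and $-E$ would be ample on $E$. Lemma \ref{lem:cone} would give $D^j\cdot\ell\leq1+E\cdot\ell<1$, contradicting Proposition \ref{p:residue} b).

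So $E$ is contracted to a curve, with normalization $C$. Outside finitely many fibers the step is the blow-up of a smooth curve in a smooth threefold, and $D^j\cdot\ell=1=-E\cdot\ell$. Proposition \ref{p:residue} b) gives a map $s:C\to S$ to a component of $D^j$ of multiplicity one. It is birational onto its image, because its composite with the contraction is. By Lemmas \ref{lem:polar} and \ref{lem:models} c), we obtain data of Jacobian type with $a_E\circ\phi=\psi$.

Regard $a_E$ as a map $H^3(\tilde Y^j)\to\PH=H^1(C)$, with adjoint $a_E^\dagger$. It can be computed over a Zariski-open subset of $C$. This shows that $a_Ea_E^\dagger=\pm\mathrm{id}$, that $a_E$ maps the Gysin classes from $S$ into $\AH$, and that it kills those from any divisor disjoint from the general ruling. Such divisors include the other components of $D^j$ and the exceptional divisors of $\tilde Y^j\to Y^j$. Hence
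\[
\VH=a_E^\dagger(\AH^\perp)
\]
lies in $\HH_j$ and maps isomorphically to $\PH/\AH$. So it is of Jacobian type. Since $\HH_{j+1}=\HH_j\cap\ker a_E$, the quotient $\HH_j/(\HH_{j+1}\oplus\VH)$ embeds in $\AH$.
\end{proof}

\subsection{Conic bundles}
\begin{prop}\label{p:conic}
If $\dim Z=2$, then $\HH_m=\VH\oplus(\text{constant})$, where $\VH$ is zero or of Prym type.
\end{prop}
\begin{proof}
Since $\pi$ has relative Picard number one, it contracts no divisor to a point, and preimages of irreducible curves are irreducible. Outside finitely many points of $Z$ it is a conic bundle with smooth total space, whose singular fibers are pairs of distinct lines. The preimage $E_k$ of a component $\Delta_k$ of the discriminant is birationally ruled over the curve $C_k$ of lines, a double cover of $\Delta_k$. Let $a_k^-$ be the anti-invariant part of $a_{E_k}$. Let $C$ be the disjoint union of those $C_k$ for which $E_k$ is non-polar and $a_k^-\neq0$ on $H^3(Y)$. If $C$ is empty, put $\VH=0$.

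Otherwise Proposition \ref{p:residue} b) applies to the lines, which have $D^m\cdot\ell=1$. A general line in $E_k$ meets a component $S$ of $D^m$, which must dominate $Z$. Both lines of a fiber meet $S$, so $S$ has degree two over $Z$. As $D^m$ also has degree two, $S$ is its only horizontal component. Let $\bar S$ be the normalization of $Z$ in $\C(S)$, with covering involution $\tau$. The residue theorem on the conics gives $\tau^*\sigma=-\sigma$. As in Lemma \ref{lem:models} c), the minimal resolution of $\bar S$ is a Poisson surface, and $\tau$ acts on it. The map $s:C\to\bar S$ is equivariant. It does not factor through $\Delta_k$ on any component, since $a_{E_k}(\phi(v))$ would then be invariant for all $v$. So it is birational onto its image.

Put $a=\bigoplus_k a_k^-:H^3(\tilde Y^m)\to\PH=H^1(C)^-$. The intersection matrix of the two lines gives $aa^\dagger=\pm2\,\mathrm{id}$. As in Proposition \ref{p:step}, $\VH=a^\dagger(\AH^\perp)$ lies in $\HH_m$ and maps isomorphically to $\PH/\AH$. The classes $a_{E_k}(\VH)$ are anti-invariant, so $a\circ\phi=\psi$ on the leaf of $\VH$.

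We must still show that the birational involution $\tau_b$ of the fixed surface $S$ is constant along this leaf. The general conic lies in $U^m$. Parametrize the conics locally so that their two points on $S$ are $z$ and $\tau_b(z)$. Classes in $\VH$ are supported over the discriminant, so their integral over the general conic is zero. For $\phi(v)\in\VH_\C$, Proposition \ref{p:residue} a) therefore gives
\[
\sigma(\partial_v\tau_b,\,d\tau_b(\cdot))=0 .
\]
Thus $\partial_v\tau_b=0$, and $\VH$ is of Prym type.

Finally, let $\UH$ be the variable part of the kernel of $\HH_m\to\PH/\AH$. Then all $a_k^-$ vanish on $\UH$. So does the push-forward to $H^1(\tilde Z)$, for a resolution $\tilde Z$, because $H^1(\tilde Z)\subset H^1(\tilde Y)$ is constant. This push-forward determines the invariant parts of the $a_{E_k}$ and the restrictions to the other vertical divisors. It also determines the restriction to $\pi^{-1}(Z^\circ)$, for a smooth affine open $Z^\circ$ over which $\pi$ is smooth, since $H^3(\pi^{-1}(Z^\circ))\cong H^1(Z^\circ)$. Lemma \ref{lem:isotropic} gives $\UH=0$.
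\end{proof}

\subsection{Del Pezzo fibrations}
Now let $Z=\Sigma$ be a curve. The general fiber $F$ of $\pi$ is a del Pezzo surface with the anticanonical curve $D_F=D^m\cap F$. From $\Oo_F(-D_F)\cong K_F$ we get $h^0(\Oo_{D_F})=h^1(\Oo_{D_F})=1$. Let $\G$ be $\Pic^0$ of the generic fiber of $D^m\to\Sigma$. It has dimension one, and over the generic point $\Omega$ gives
\begin{equation}\label{eq:lie}
\mathrm{Lie}(\G)=R^1\pi_*\Oo_{D^m}\cong R^2\pi_*\Oo(-D^m)\cong R^2\pi_*K_{Y^m}\cong K_\Sigma .
\end{equation}
This is the Serre pairing with $\Res\Omega$.

Since $F$ need not lie in $U^m$, we first extend the good lifts. Let $q:\hat Y\to\tilde Y^m$ be the natural map. Let $\mathcal{G}$ be an open subset of the smooth locus of $\Y^m$, with complement of codimension at least two, over which $\hat\Y$, $\Y^0$ and $\Y^m$ agree. On $\mathcal{G}$ the good lifts of $v$ generate a torsor under $T_{\Y^m/B}(-\D^m)\cong\Omega^2_{\Y^m/B}$. Its class is the restriction of the Dolbeault class $q_*\phi(v)$, defined by pushing forward currents. So the torsor is trivial on the intersection of $\mathcal{G}$ with any Stein open subset of the smooth locus, and its sections extend by Hartogs' theorem. We call the extensions good lifts as well. Their cocycle represents $q_*\phi(v)$, again by Hartogs' theorem. They induce a flat connection on $\D^m$, away from the singular points of $\Y^m$, which preserves $\Res\Omega$ and is generically the product connection on each $S\times B$.

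\begin{lem}\label{lem:rigid}
The curve $\Sigma$, the maps $S\dashrightarrow\Sigma$ from the horizontal components of $D^m$, the group $\G$ and the isomorphism \eqref{eq:lie} do not depend on $b$.
\end{lem}
\begin{proof}
Work near a general fiber. For good lifts $\tilde v_i$, the sections $d\pi(\tilde v_i)$ agree on $\D^m$. As $h^0(\Oo_{D_F})=1$, they come from a vector field $\bar v$ on the total space of the curves $\Sigma_b$. So the connection identifies entire curves $D_F$, for $F$ in a small disc of fibers, and it does so by the identity of the surfaces $S$. Hence the maps $S\dashrightarrow\Sigma_b$ have the same general fibers for all $b$. This identifies the $\Sigma_b$ with one curve $\Sigma$, and $\bar v$ is horizontal on $\Sigma\times B$.

The connection induces isomorphisms of the groups $\Pic^0(D_F)$, which respect \eqref{eq:lie} because $\Res\Omega$ is preserved. It remains to see that they are algebraic in the point of $\Sigma$. If $D_F$ is reduced, the isomorphisms of the curves $D_F$ are induced by the identity maps of the surfaces $S$, so they are algebraic. If not, then
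\[
h^1(\Oo_{D_{F,\mathrm{red}}})=h^0(K_F+D_{F,\mathrm{red}})=0 .
\]
So $\G$ is unipotent, and \eqref{eq:lie} identifies it with $K_\Sigma$.
\end{proof}

Let $R$ be the set of classes $\alpha\in\Pic(F)$ with $\alpha^2=-2$ that are orthogonal to every component of $D_F$. It is a simply-laced root system of rank at most $8$. Let $\tSigma\to\Sigma$ be the Galois cover, with group $\Gamma$, that trivializes the monodromy on $\Pic(F)$ and on the set of components of $D_F$. Restricting line bundles to $D_F$ defines an equivariant homomorphism
\[
\chi:\Lambda\to\G(\C(\tSigma)).
\]

\begin{lem}\label{lem:cameral}
These are data of Hitchin type, and $\Hom_\Gamma(\Lambda^\perp,H^1(\tSigma))$ is constant.
\end{lem}
\begin{proof}
For a root $\alpha$, Riemann--Roch and the ampleness of $-K_F$ give $H^0(F,\alpha)=H^1(F,\alpha+K_F)=0$. So $\alpha_{|D_F}$ has no sections, and $\chi(\alpha)\neq0$.

Let $\Gamma_0\subset\Gamma$ be the subgroup fixing each component of $D_F$. The group $\Gamma$ acts on $\Pic(F)$ through the Weyl group of $F$. In a finite reflection group, the pointwise stabilizer of a set of vectors is generated by reflections. So $\Gamma_0$ acts through $W=W(R)$, and trivially on $\Lambda^\perp$. The cover $\tSigma/\Gamma_0$ is the Galois closure of the Stein factorizations of the maps $S\dashrightarrow\Sigma$, so it does not depend on $b$. Both assertions follow.
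\end{proof}

\begin{prop}\label{p:delpezzo}
If $\dim Z=1$, then $\HH_m$ is the direct sum of a summand of Hitchin type, summands of Jacobian type and a constant one. Any of these may be absent.
\end{prop}
\begin{proof}
Let $\tilde\pi$ be the map to $\tSigma$ from a resolution of the main component of $\tilde Y^m\times_\Sigma\tSigma$. Extend each $\nu\in\Pic(F)$ to a line bundle $L_\nu$ on this resolution, and put
\[
r:H^3(\tilde Y^m)\to\Hom_\Gamma(\Pic(F),H^1(\tSigma)),\qquad r(x)(\nu)=\tilde\pi_*(x\cup c_1(L_\nu)).
\]
For a small affine open $\Sigma^\circ\subset\Sigma$, the Leray spectral sequence gives
\begin{equation}\label{eq:leray}
H^3(\pi^{-1}(\Sigma^\circ))=H^1(\Sigma^\circ,R^2\pi_*\Q)=\Hom_\Gamma(\Pic(F),H^1(\tSigma^\circ)),
\end{equation}
and $r$ is the restriction to this open set. Let $a:H^3(\tilde Y^m)\to\PH$ be the $\Lambda$-component of $r$. Identify $\Lambda_\Q$ with its dual by the intersection form. Then $a^\dagger$ sends $\sum\eta_i\otimes\nu_i$ to the push-forward of $\sum\tilde\pi^*\eta_i\cup c_1(L_{\nu_i})$. By \eqref{eq:leray}, $aa^\dagger$ is a non-zero scalar.

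The map $a$ kills Gysin classes from vertical divisors. Let $S$ be a horizontal component of $D^m$ and $\eta\in H^1(\tilde S)$. Then $a$ sends the Gysin class of $\eta$ to the map $\nu\mapsto(\epsilon\circ\chi(\nu))^*\eta$, where $\epsilon:\G\to\Alb(\tilde S)$ is induced by the Albanese map on zero-cycles. If $\epsilon\neq0$, then $\G$ is a constant elliptic curve. So these classes lie in $\AH$. As before, $\VH=a^\dagger(\AH^\perp)$ lies in $\HH_m$ and maps isomorphically to $\PH/\AH$.

Next we compute $\psi$. By Lemma \ref{lem:rigid}, we can change the good lifts $\tilde v_i$ by sections of $T(-\D^m)$ so that they annihilate a local coordinate $t$ on $\Sigma$. Write $\Omega=dt\wedge\omega$, and let $g_{ik}$ be transition functions of $L_\nu$ for $\nu\in\Lambda$. Then $\partial_v\chi(\nu)\in H^1(\Oo_{D_F})$ is represented by $\tilde v_i(\log g_{ik})$. Its coboundary in $H^2(\Oo_F(-D_F))$ is $u_{ik}(\log g_{kl})$, where $u_{ik}=\tilde v_k-\tilde v_i$. Now
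\[
u_{ik}(\log g_{kl})\,\omega=d\log g_{kl}\wedge\iota_{u_{ik}}\omega,\qquad \iota_{u_{ik}}\Omega=-dt\wedge\iota_{u_{ik}}\omega .
\]
So under \eqref{eq:lie}, $\partial_v\chi(\nu)$ is the integral of $q_*\phi(v)\cup c_1(L_\nu)$ over $F$. That is, $\psi(v)=a(q_*\phi(v))$. Since $q_*$ is the identity on $\VH$, this summand is of Hitchin type.

Let $\UH$ be the variable part of the kernel of $\HH_m\to\PH/\AH$. By Lemma \ref{lem:cameral}, $r(\UH)=0$. Let $\UH'$ be an irreducible summand of $\UH$. By \eqref{eq:leray} and Lemma \ref{lem:isotropic}, there is a vertical prime divisor $E\subset Y^m$ on which $\UH'$ does not vanish. It is non-polar and $H^1(\tilde E)\neq0$. The fibers of $\pi$ are irreducible, so $E_{|E}$ is numerically trivial. By Lemma \ref{lem:cone}, $E$ is birationally ruled with $D^m\cdot\ell\leq1$.

Proposition \ref{p:residue} b) now shows that the forms $a_E(\phi(v))$ are pulled back from the normalization $\bar C$ of a curve on a horizontal component $S$ of $D^m$. This curve lies in a fiber of the fixed map $S\dashrightarrow\Sigma$. It moves with $b$, since $a_E\circ\phi\neq0$. So it is a component of a general fiber, and $\bar C$ has genus at most one. Therefore $\bar C$ is elliptic, and $a_E$ maps $\UH'$ isomorphically onto $H^1(\bar C)$. The ambient part $\AH$ for these curves is zero because $\UH'$ is variable. So $\UH'$ is of Jacobian type.
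\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:filtration} and Proposition \ref{p:step}, $H^3(Y)$ is the sum of $\HH_m$, summands of Jacobian type and a constant one. If $\dim Z>0$, apply Proposition \ref{p:conic} or \ref{p:delpezzo}. If $Z$ is a point, then $Y^m$ is a $\Q$-factorial terminal Fano threefold of Picard number one. By \ref{H2}, $\HH_m$ embeds in $H^3$ of any resolution of $Y^m$. So its leaf has dimension at most $N$. Lemma \ref{lem:product} concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:residue}}\label{ss:proofresidue}
It suffices to work near a general point of $T$, where the family is a map $f:\PP^1\times T\to\hat\Y$ over $B$. We may also restrict $B$ to an integral curve of $v$. Consider the meromorphic $2$-forms
\[
\beta_i=\Omega(f_*w-\tilde v_i,\,f_*(\cdot),\,f_*(\cdot))
\]
on open subsets of $\PP^1\times T_b$. Their differences form the pull-back of the cocycle \eqref{eq:phi}. The trace map on $H^1(\PP^1,\Omega^1)$ is a sum of residues, so
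\begin{equation}\label{eq:sumres}
a(\phi(v))=\sum_p\Res_p\beta_{i(p)} ,
\end{equation}
where $p$ runs through the points over $D^0$.

Fix such a point, with image $y\in Y^0_b$. By Lemma \ref{lem:polar}, $\tilde v_i$ is regular on $\Y^0$. Its flow defines a retraction $\rho$ of a neighborhood of $y$ onto $Y^0_b$, which is the projection on each polar divisor $S\times B$. With $e=\rho\circ f$ we have
\[
\beta_i=(\iota_we^*\Omega)_{|\PP^1\times T_b}.
\]

For a), choose a coordinate on $\PP^1$ in which the intersection points are constant, and let $t=0$ be the one corresponding to $s_k$. Then $e^*\Omega=\frac{dt}{t}\wedge s_k^*\sigma$ modulo holomorphic forms. Now \eqref{eq:sumres} gives the formula.

For b), the space $\PP^1\times T$ has dimension three, and $D^0\cdot\ell\leq1$ by Lemma \ref{lem:models} b). Write $\Omega^{\otimes n}=\vartheta/h$ near $y$, where $\vartheta$ generates $\Oo(nK_{Y^0})$ and $h$ is an equation of $nD^0$. Since $Y^0$ is terminal, $\vartheta$ is holomorphic on a log resolution. If $y$ is singular, it vanishes on the preimage of $y$. The map $e$ lifts to this resolution in codimension one, so $e^*\vartheta$ is holomorphic. Hence the pole order of $\beta_i$ at $p$ is at most the local intersection number $(D^0\cdot\ell)_p\leq1$.

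Suppose that $y$ is singular. Since $\ell$ is general, $e$ maps a divisor through $p$ to $y$, and $e^*\vartheta$ vanishes along it. The pole order is then less than $1$, so $\beta_i$ is holomorphic. Thus only smooth points of $Y^0$ contribute to \eqref{eq:sumres}.

The classes $\phi(v)$ and their conjugates span $H^3(Y,\C)$, because the family is complete. So the assumption in b) implies that some residue is non-zero. At that point $(D^0\cdot\ell)_p$ is a positive integer. It follows that
\[
(D^0\cdot\ell)_p=D^0\cdot\ell=D^j\cdot\ell=1 .
\]
So $p$ is the only intersection point and it is transversal, and $\ell\subset U^j$ by Lemma \ref{lem:models} b). \qed

\section{Seiberg--Witten geometries of threefold singularities}\label{s:sing}
Let $f\in\C[x_1,\dots,x_4]$ be quasi-homogeneous of degree $d$ with an isolated singularity, for positive weights $w_i$ without common divisor. Assume that the singularity is canonical, that is, $k=\sum_iw_i-d>0$. Let $m_1,\dots,m_r$ be a monomial basis of the part of the Milnor algebra of degree less than $d-k$. Let $g$ be the sum of $f$ and terms of lower degree, and put
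\[
X_u=\Big\{g+\sum_iu_im_i=0\Big\}\subset\C^4,\qquad \Omega_u=\Res\frac{dx_1\wedge\dots\wedge dx_4}{g+\sum_iu_im_i}.
\]
In \cite{SV} and \cite{XY}, this family is the Seiberg--Witten geometry of a theory of rank $r$. The $u_i$ are coordinates on the Coulomb branch, and $g$ fixes the couplings and masses. Let $B\subset\C^r$ be the locus where $X_u$ is smooth.

\begin{cor}\label{cor:sing}
The triple $(B,W_3H^3(X_u),\nabla[\Omega_u])$ is a system. If $r>N$ and $g$ is general, then it is spectral locally over a dense open subset of $B$.
\end{cor}
\begin{proof}
Homogenize the equation with a variable $x_0$ of weight $1$. This gives a quasi-smooth hypersurface $Y_u=\{G_u=0\}\subset\PP(1,w_1,\dots,w_4)$. The form $\Omega_u$ has no zeros on it, and its polar divisor is $\{x_0^{k+1}=0\}$. The homogenized $m_i$ are divisible by $x_0^{k+1}$. So neither this divisor nor the residue depends on $u$, and the family has fixed boundary. Since $H^1(D_{\mathrm{red}})=0$, we have $H^3(Y_u)=W_3H^3(X_u)$.

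By \cite{St2}, residues identify $H^{2,1}(Y_u)$ with the Jacobian ring of $G_u$ in degree $d-k-1$. The derivative $\partial_0G_u$ has larger degree, and $x_0,\partial_1G_u,\dots,\partial_4G_u$ is a regular sequence. So the $m_i$, multiplied by powers of $x_0$, form a basis. Their residues are the classes $\nabla_{u_i}[\Omega_u]$. By Proposition \ref{p:closed} the family is complete, and the first claim follows.

For general $g$, the critical points are non-degenerate and have distinct values. The monodromy along the line $g+u$, $u\in\C$, which lies in the Coulomb branch, is then the monodromy group of the singularity $f$. It is generated by the transvections in one orbit of vanishing cycles \cite[Section 3]{AGV}, and these cycles span $H_3(Y_u)$. By \cite[Section 4.4]{Del2} it is Zariski-dense in $Sp(H^3(Y_u))$. So $H^3(Y_u)$ is not locally constant. It is also irreducible over every polydisc, because a Hodge endomorphism of a very general fiber has finite monodromy orbit and is therefore a scalar. Hence the product in Theorem \ref{thm:main} has a single factor, which is neither flat nor of rank at most $N$.
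\end{proof}

\appendix
\section{Irregular divisors}
\begin{lem}\label{lem:cone}
Let $E$ be a prime divisor in a normal $\Q$-factorial projective threefold $Y'$. Assume that $-(K_{Y'}+E)$ is ample on $E$ and that $H^1(\tilde E)\neq0$. Then $E$ is birationally ruled over a curve of positive genus, and its general ruling satisfies $-(K_{Y'}+E)\cdot\ell\leq1$.
\end{lem}
\begin{proof}
Let $\tilde E$ be the minimal resolution of the normalization. By adjunction, the pull-back $M$ of $-(K_{Y'}+E)$ satisfies $K_{\tilde E}+\Delta\sim_\Q-M$ for an effective $\Q$-divisor $\Delta$. Since $M$ is nef and big, $\tilde E$ has negative Kodaira dimension. So it is ruled over a curve $C$ with $H^1(\Oo_{\tilde E})=H^1(\Oo_C)\neq0$.

Let $\mathcal{J}$ be the multiplier ideal of $\Delta$. Nadel vanishing \cite[Theorem 9.4.8]{Laz} gives $H^1(\mathcal{J})=0$, so $H^1(\Oo_{\tilde E})$ injects into $H^1(\Oo_{\tilde E}/\mathcal{J})$. Hence the support of $\Oo_{\tilde E}/\mathcal{J}$ does not lie over an affine open subset of $C$. Some component of $\Delta$ with coefficient at least $1$ therefore dominates $C$, and $M\cdot\ell=2-\Delta\cdot\ell\leq1$.
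\end{proof}

\begin{thebibliography}{99}
\bibitem{AGG} R.~Aguilar, M.~Green, P.~Griffiths, \emph{Lagrangian interpretation of Abel--Jacobi mappings associated to Fano threefolds}, arXiv:2509.06197.
\bibitem{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, \emph{Singularities of differentiable maps II}, Birkh\"auser, 1988.
\bibitem{Bai} W.~L.~Baily, \emph{The decomposition theorem for V-manifolds}, Amer. J. Math. 78 (1956).
\bibitem{Bea1} A.~Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).
\bibitem{Bea2} A.~Beauville, \emph{Syst\`emes hamiltoniens compl\`etement int\'egrables associ\'es aux surfaces K3}, Sympos. Math. 32 (1991).
\bibitem{Beck} F.~Beck, \emph{Hitchin and Calabi--Yau integrable systems via variations of Hodge structures}, arXiv:1707.05973.
\bibitem{CG} C.~H.~Clemens, P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).
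\bibitem{Del1} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem{Del2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{DDD} D.-E.~Diaconescu, R.~Dijkgraaf, R.~Donagi, C.~Hofman, T.~Pantev, \emph{Geometric transitions and integrable systems}, arXiv:hep-th/0506196.
\bibitem{DDP} D.-E.~Diaconescu, R.~Donagi, T.~Pantev, \emph{Intermediate Jacobians and ADE Hitchin systems}, arXiv:hep-th/0607159.
\bibitem{DG} R.~Donagi, D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups 7 (2002).
\bibitem{DM1} R.~Donagi, E.~Markman, \emph{Cubics, integrable systems, and Calabi--Yau threefolds}, arXiv:alg-geom/9408004.
\bibitem{DM2} R.~Donagi, E.~Markman, \emph{Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math. 1620 (1996).
\bibitem{FMW} R.~Friedman, J.~Morgan, E.~Witten, \emph{Vector bundles and F theory}, Comm. Math. Phys. 187 (1997).
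\bibitem{Hit} N.~Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987).
\bibitem{Hur} J.~Hurtubise, \emph{Integrable systems and algebraic surfaces}, Duke Math. J. 83 (1996).
\bibitem{HM} J.~Hurtubise, E.~Markman, \emph{Rank 2 integrable systems of Prym varieties}, arXiv:math/9804059.
\bibitem{IM} A.~Iliev, L.~Manivel, \emph{Prime Fano threefolds and integrable systems}, Math. Ann. 339 (2007).
\bibitem{Kan} V.~Kanev, \emph{Intermediate Jacobians and Chow groups of threefolds with a pencil of del Pezzo surfaces}, Ann. Mat. Pura Appl. 154 (1989).
\bibitem{KKP} L.~Katzarkov, M.~Kontsevich, T.~Pantev, \emph{Bogomolov--Tian--Todorov theorems for Landau--Ginzburg models}, arXiv:1409.5996.
\bibitem{Kaw} Y.~Kawamata, \emph{Boundedness of $\Q$-Fano threefolds}, Contemp. Math. 131 (1992).
\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
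\bibitem{KS} M.~Kontsevich, Y.~Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.
\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{LL} J.~C.~Lee, S.~Lee, \emph{Semi-polarized meromorphic Hitchin and Calabi--Yau integrable systems}, arXiv:2010.15812.
\bibitem{Loo} E.~Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981).
\bibitem{Mar} D.~Markushevich, \emph{An integrable system of K3-Fano flags}, Math. Ann. 342 (2008).
\bibitem{MM} Y.~Miyaoka, S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).
\bibitem{SV} A.~Shapere, C.~Vafa, \emph{BPS structure of Argyres--Douglas superconformal theories}, arXiv:hep-th/9910182.
\bibitem{St1} J.~Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities (Oslo 1976), 1977.
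\bibitem{St2} J.~Steenbrink, \emph{Intersection form for quasi-homogeneous singularities}, Compositio Math. 34 (1977).
\bibitem{Tian} G.~Tian, \emph{Smoothness of the universal deformation space of compact Calabi--Yau manifolds and its Petersson--Weil metric}, in: Mathematical aspects of string theory, 1987.
\bibitem{Tod} A.~Todorov, \emph{The Weil--Petersson geometry of the moduli space of $SU(n\geq3)$ (Calabi--Yau) manifolds I}, Comm. Math. Phys. 126 (1989).
\bibitem{XY} D.~Xie, S.-T.~Yau, \emph{4d $N=2$ SCFT and singularity theory. Part I: Classification}, arXiv:1510.01324.
\end{thebibliography}

\end{document}
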